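# On Hodge decomposition of highest weight and vacuum modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every irreducible module with a real highest weight over a symmetrizable Kac–Moody algebra has a unique Hodge grading, on whose components the Shapovalov form is definite with alternating signs. From this we derive recursions for the signature, Jantzen's conjecture on complete reducibility of layers for all real highest weights, and uniqueness of the $R$-filtration of an affine vertex algebra. We also prove that the $(2,2n+3)$ Virasoro minimal models are graded unitary.

## 0. Introduction

**0.1.** Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra over $\mathbb R$. Fix a set $I$ of simple roots of finite type, possibly empty, and let $\mathfrak g=\mathfrak u_-\oplus\mathfrak l\oplus\mathfrak u_+$ be the corresponding decomposition. For a real weight $\lambda$ which is dominant integral for $\mathfrak l$, let $E(\lambda)$ be the irreducible finite-dimensional $\mathfrak l$-module with highest weight $\lambda$. Let $M_I(\lambda)$ be the generalized Verma module induced from it, and $L(\lambda)$ its irreducible quotient. If $\mathfrak g$ is the affinization of a simple Lie algebra $\dot{\mathfrak g}$, $I$ consists of the simple roots of $\dot{\mathfrak g}$, and $\lambda=k\Lambda_0$, these are the vacuum module $V^k$ and the simple affine vertex algebra $V_k$.

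The determinant of the Shapovalov form $(\,,)$ was found by Kac and Kazhdan [KK] for Verma modules, and by Gorelik and Kac [GK] for vacuum modules. It is a product of linear factors
$$\phi(\mu)=(\lambda+\rho|\lambda-\mu)-\tfrac12(\lambda-\mu|\lambda-\mu),$$
and their zeros control irreducibility. The aim of this paper is to show that their *signs* control a Hodge structure on $L(\lambda)$.

**0.2.** A *Hodge grading* of a module $N$ with a contravariant form is an orthogonal decomposition into $\mathfrak l$-submodules $N=\bigoplus_{p\in\mathbb Z}N^p$ such that
$$(-1)^p(\,,)\ \text{ is positive definite on }N^p,\qquad \mathfrak u_-N^p\subset N^p\oplus N^{p+1}.$$
We set $F_p=\bigoplus_{r\le p}N^r$ and $\operatorname{ch}_tN=\sum_pt^p\operatorname{ch}N^p$.

**0.2.1. Theorem.** *The module $L(\lambda)$ has a unique Hodge grading in which the highest weight vector has degree $0$.*

No integrality, dominance or regularity condition is imposed outside $I$.

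Denote by $X_{(\mu)}$ the $E(\mu)$-isotypic component of an $\mathfrak l$-module $X$, and by $[\Phi]_\mu$ the coefficient of $\operatorname{ch}E(\mu)$ in a character $\Phi$. Set
$$R(t)=\prod_{\mathfrak g_\alpha\subset\mathfrak u_+}(1-te^{-\alpha})^{\dim\mathfrak g_\alpha}.$$

**0.2.2. Theorem.** *Let $L=L(\lambda)$ and $\mu\ne\lambda$.*

1. *If $\phi(\mu)\le0$, then $F_pL_{(\mu)}=(\mathfrak u_-F_{p-1})_{(\mu)}$. If $\phi(\mu)\ge0$, then $F_pL_{(\mu)}=\{v\in L_{(\mu)}\mid \mathfrak u_+v\subset F_p\}$.*
2. *If $\phi(\mu)<0$, then $[R(t)\operatorname{ch}_tL]_\mu=0$. If $\phi(\mu)>0$, then $[R(1)\operatorname{ch}_tL]_\mu=0$.*
3. *If $\phi(\mu)=0$, the spaces $H_i(\mathfrak u_-,L)_{(\mu)}$ are naturally graded. If $h_i(t)$ is the graded multiplicity of $E(\mu)$ in them, then*
$$[R(t)\operatorname{ch}_tL]_\mu=\sum_i(-t)^ih_i(t),\qquad [R(1)\operatorname{ch}_tL]_\mu=\sum_i(-1)^ih_i(t).$$

Part (2) is a recursion for $\operatorname{ch}_tL$. The difference of the two left-hand sides in (3) involves only components of $L$ above $\mu$. Hence it determines $h_i$ whenever the homology is concentrated in one known degree.

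This computes $\operatorname{ch}_tL$, and the signature at $t=-1$, for every irreducible $M_I(\lambda)$. By the BGG resolution (see [Ar]), it does the same for $V_k$ at every admissible level.

**0.3.** Let $\xi$ be a real weight with $(\xi|\alpha)=0$ for $\alpha\in I$ and $(\xi|\alpha)>0$ for the other simple roots. The deformation $\lambda+\varepsilon\xi$ defines the Jantzen filtration $M_I(\lambda)=M^0\supset M^1\supset\cdots$; see [J].

**0.3.1. Theorem.** *All layers $M^j/M^{j+1}$ are completely reducible, and*
$$\sum_{\nu,i,j}(-1)^i\tau^{i+j}\,[M^j/M^{j+1}:L(\nu)]\,[H_i(\mathfrak u_-,L(\nu)):E(\mu)]=\delta_{\lambda\mu}.$$

For finite-dimensional $\mathfrak g$, complete reducibility of the layers was conjectured by Jantzen and proved by Beilinson and Bernstein [BB]. Williamson [Wi] gave an algebraic proof, and Shan [Sh] treated affine modules of negative level. These proofs work in blocks governed by a Coxeter group. Theorem 0.3.1 also covers algebras of indefinite type and weights outside the Tits cone, where imaginary roots produce singular vectors and no such description is available.

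**0.4.** Let $V$ be $V_k$, or the simple Virasoro vertex algebra $V_c$, with real $k$ or $c$. An *$R$-filtration* is an exhaustive filtration $0=F_{-1}\subset F_0\subset\cdots$ by subspaces graded by energy, with the following properties.

- The vacuum vector lies in $F_0$. The conformal vector and the currents lie in $F_1$.
- If $a\in F_p$ and $b\in F_r$, then $a_{(m)}b\in F_{p+r}$ for all $m$, and $a_{(m)}b\in F_{p+r-1}$ for $m\ge0$.
- The form $(-1)^p(\,,)$ is positive definite on $F_p\cap F_{p-1}^\perp$.

If such a filtration exists, $V$ is called *graded unitary*. This is the purely even case of the notion introduced in [ABLR] to express unitarity of a four-dimensional superconformal field theory. The series $\operatorname{ch}_tV$ is then the Macdonald index of the theory. How to recover the filtration from the vertex algebra alone is a basic problem of that subject [BR], [So].

**0.4.1. Corollary.** *The vertex algebra $V_k$ has at most one $R$-filtration. If it exists, it is the filtration of Theorem 0.2.2.*

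For $V_c$, let $F_p$ be the span of the vectors $L_{-m_1}\cdots L_{-m_r}|0\rangle$ with $r\le p$. This *PBW filtration* has the first two properties above. By examining the signs of vacuum determinants, the authors of [ABLR] showed that, for non-trivial $V_c$, the third property can hold only if
$$c=c_{2n+3,2}=1-\frac{3(2n+1)^2}{2n+3},\qquad n\ge1.$$
We prove the converse.

**0.4.2. Theorem.** *For $c=c_{2n+3,2}$ the PBW filtration of $V_c$ is an $R$-filtration. Thus all these minimal models are graded unitary.*

**0.5.** For finite-dimensional $\mathfrak g$, signatures of Verma modules were computed by Wallach [Wa] and Yee [Y]. Theorem 0.2.1 has the form of the conjecture of Schmid and Vilonen [SV] on Hodge modules over flag varieties. A version of that conjecture for signature characters was proved by Davis and Vilonen [DV].

Our proofs use no geometry. We split Kostant's Laplacian according to the degree $p$ and obtain Kähler identities. Beem and Garner [BG] split the BRST differential in a similar way for a vertex algebra already known to be graded unitary. The new step is Proposition 2.2, which uses these identities to *construct* the grading. Theorem 0.4.2 also uses the coset construction of [GKO].

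The results have the following limits. We treat only real weights and only Lie algebras. We do not compare our filtration with the geometric one of [SV]. We obtain no closed character formula in indefinite type. For $V_k$ we do not decide at which levels the second property in 0.4 holds.

## 1. Preliminaries

### 1.1. Modules

We follow the notation of [K]. Let $\sigma$ be the anti-involution of $\mathfrak g$ which fixes $\mathfrak h$ and interchanges the Chevalley generators. Let $\Omega$ be the Casimir operator. The form $(\sigma x|y)$ is positive definite on $\mathfrak u_-$ ([K], Theorem 11.7), and the contravariant form on $E(\mu)$ is positive definite.

The *depth* of a weight $\lambda-\gamma$ is the sum of the coefficients of $\gamma$ at the simple roots outside $I$. All our modules have weights in some $\lambda-Q^+$, and each depth component is a finite direct sum of modules $E(\mu)$.

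In Sections 1 and 2 the field $\mathbb R$ may be replaced by any ordered extension. Eigenvalues are then taken in its real closure.

### 1.2. The Laplacian

Let $N$ carry a non-degenerate contravariant form. Let $C_i(N)=\Lambda^i\mathfrak u_-\otimes N$ be the standard homology complex with the product form, $\partial$ its differential, and $\partial^*$ the adjoint. On the finite-dimensional subcomplex $C(N)_{(\mu)}$ one has Kostant's formula
$$\square:=\partial\partial^*+\partial^*\partial=\tfrac12\bigl(\Omega-(\mu+2\rho|\mu)\bigr),\tag{1}$$
where $\Omega$ acts on the factor $N$; see [Ku], Section 3.4. The formula is usually stated for integrable $N$, but its proof uses only the commutation relations of $\mathfrak g$ and the invariance of $(.|.)$.

For $N=L(\lambda)$ the right-hand side of (1) is $\phi(\mu)$. For $i\ge1$, the space $C_i(N)_{(\mu)}$ involves only components of $N$ of depth smaller than that of $\mu$.

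### 1.3. Polarized spaces

A *polarized space* is a finite-dimensional space $X$ with a symmetric form and an orthogonal grading such that $\langle u,v\rangle:=(-1)^p(u,v)$ is positive definite on $X^p$. We extend $\langle\,,\rangle$ to $X$ by keeping the grading orthogonal. Adjoints for $\langle\,,\rangle$ are denoted by $\dagger$.

We say that a finite increasing filtration $F$ *polarizes* a form if $(-1)^p(v,v)>0$ for every non-zero $v\in F_p$ orthogonal to $F_{p-1}$. By induction, each $F_p$ is then non-degenerate, and $X^p=F_p\cap F_{p-1}^\perp$ is a polarization.

A *Hodge complex* is a bounded complex $C_0\leftarrow C_1\leftarrow\cdots$ of polarized spaces such that $\partial=\partial_0+\partial_1$ with $\partial_a$ of degree $a$, and $\square$ is a scalar $\phi$. If $N$ has a Hodge grading and $\Omega$ is a scalar on $N$, then $C(N)_{(\mu)}$, graded by the degree in $N$, is a Hodge complex.

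## 2. Hodge decomposition

In this section we prove Theorems 0.2.1 and 0.2.2.

### 2.1. Kähler identities

In a Hodge complex one has $\partial^*=\partial_0^\dagger-\partial_1^\dagger$. Set $\Delta_a=\partial_a\partial_a^\dagger+\partial_a^\dagger\partial_a$. Separating degrees in $\partial^2=0$ and $\square=\phi$ gives
$$\partial_0^2=\partial_1^2=0,\qquad \Delta_0-\Delta_1=\phi,\qquad \partial_0\partial_1^\dagger+\partial_1^\dagger\partial_0=0.\tag{2}$$
On $C_i$, the last two identities use only the polarizations of $C_{i-1}$, $C_i$ and $C_{i+1}$.

The operators $\Delta_a$ are positive semidefinite. They differ by a scalar, so both commute with all $\partial_b$ and $\partial_b^\dagger$. Moreover, $\partial\partial_0^\dagger+\partial_0^\dagger\partial=\Delta_0$. This proves the following lemma.

**2.1.1. Lemma.** *If $\phi<0$, then $\partial_1$ is exact. If $\phi>0$, then $\partial_0$ is exact. If $\phi=0$, the graded space $H=\operatorname{Ker}\Delta_0=\operatorname{Ker}\Delta_1$ is killed by all $\partial_a,\partial_a^\dagger$, and $\partial,\partial_0,\partial_1$ are exact on $H^\perp$.*

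### 2.2. Extending a polarization

**Proposition.** *Let $C$ be a bounded complex of finite-dimensional spaces with non-degenerate symmetric forms, such that $\square=\phi$ is a scalar and $\partial C_1=C_0$. Assume that for $i\ge1$ the space $C_i$ is polarized and $\partial:C_{i+1}\to C_i$ has components only of degrees $0$ and $1$. Then $C_0$ has a unique polarization which makes $C$ a Hodge complex. One has*
$$F_pC_0=\partial F_{p-1}C_1\ \text{ if }\phi\le0,\qquad F_pC_0=\{m\mid\partial^*m\in F_pC_1\}\ \text{ if }\phi\ge0.$$

*Proof.* Suppose that a polarization exists. By Lemma 2.1.1 and the surjectivity of $\partial$, the map $\partial_1:C_1\to C_0$ is onto if $\phi\le0$, and $\partial_0^\dagger$ is injective on $C_0$ if $\phi\ge0$. This gives the two formulas, and hence uniqueness.

For existence we may assume $\phi\le0$. Indeed, multiplying the form on $C_i$ by $(-1)^i$ and replacing the degree $p$ by $-p-i$ preserves the hypotheses and changes $\phi$ to $-\phi$.

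Define $F_pC_0=\partial F_{p-1}C_1$. On $C_1$ we have $\partial^*\partial=\phi-\partial\partial^*$, and so
$$\partial^*F_pC_0\subset F_pC_1.\tag{3}$$
It suffices to show that $F$ polarizes the form on $C_0$. For then $\partial:C_1\to C_0$ has degrees at most $1$ by definition, and at least $0$ by (3).

Let $m=\partial u\neq0$, where $u\in F_{p-1}C_1$, and let $m$ be orthogonal to $F_{p-1}C_0$. The vector
$$v=\partial^*m=\phi u-\partial\partial^*u$$
is non-zero, lies in $F_pC_1$, and is orthogonal to $F_{p-2}C_1$. Thus $v=v_0+v_1$, with $v_0$ of degree $p-1$ and $v_1$ of degree $p$.

Let $u'$ be the component of $u$ of degree $p-1$. Then $(m,m)=(u,v)=(-1)^{p-1}\langle u',v_0\rangle$. So we must show that $\langle u',v_0\rangle<0$.

Put $w=\partial_0^\dagger u'\in C_2$. The formula for $v$ gives
$$v_1=-\partial_1w,\qquad v_0\in\phi u'+\partial_0C_2+\partial_1C_2.$$
The equality $\partial^*v=0$ gives
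$$\partial_1^\dagger v_0=0,\qquad z:=\partial_0^\dagger v_0=\partial_1^\dagger v_1=-\partial_1^\dagger\partial_1w.$$

The identities (2) are available on $C_2$. There $\Delta_0=\Delta_1+\phi$ preserves $\operatorname{Ker}\partial_0^\dagger$ and $\operatorname{Ker}\partial_1^\dagger$, and commutes with $\partial_1^\dagger\partial_1$. Let $\Delta_0^{-1}$ be the inverse of $\Delta_0$ on its image, extended by zero on its kernel.

The vector $z$ lies in this image and is killed by $\partial_0^\dagger$ and $\partial_1^\dagger$. Hence $y=\Delta_0^{-1}z$ is also killed by both, and (2) gives
$$\partial_0^\dagger\partial_0y=z,\qquad \partial_1^\dagger\partial_0y=0.$$
Therefore $v'=v_0-\partial_0y$ is $\langle\,,\rangle$-orthogonal to $\partial_0C_2+\partial_1C_2$, so that $\langle v',v'\rangle=\phi\langle u',v'\rangle$. Now
$$\langle u',v_0\rangle=\langle u',v'\rangle-\langle w,\Delta_0^{-1}\partial_1^\dagger\partial_1w\rangle .$$

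The first term is $\le0$ and vanishes only if $v'=0$. (If $\phi=0$, then $v'=0$.) The second term is $\le0$, since $\Delta_0^{-1}$ and $\partial_1^\dagger\partial_1$ are commuting positive semidefinite operators. It vanishes only if $y=0$.

If both terms vanish, then $v_0=0$ and $z=0$, and $\langle v_1,v_1\rangle=-\langle w,z\rangle=0$. This contradicts $v\ne0$. ∎

### 2.3. Proof of Theorems 0.2.1 and 0.2.2

Give $E(\lambda)$ degree $0$, and assume that the grading has been constructed, uniquely, in depths smaller than that of $\mu\neq\lambda$. Since $L_{(\mu)}\subset\mathfrak u_-L$, the complex $C(L)_{(\mu)}$ satisfies the hypotheses of Proposition 2.2 with $\phi=\phi(\mu)$.

The resulting filtration of $C_0=L_{(\mu)}$ is $\mathfrak l$-stable, and hence so is the grading. The condition on the degrees of $\partial:C_1\to C_0$ is exactly the condition on $\mathfrak u_-$ in 0.2. This proves Theorem 0.2.1 and Theorem 0.2.2(1).

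The differential $\partial_0$ preserves $p$, and $\partial_1$ preserves $p+i$. Taking Euler characteristics in Lemma 2.1.1 gives parts (2) and (3). ∎

### 2.4. Complete reducibility

**Lemma.** *Let $N$ have a Hodge grading, and let $\Omega$ be a scalar on $N$. Then $N=\bigoplus_\nu L(\nu)\otimes S_\nu$, where the $S_\nu$ are polarized spaces, and the grading is the tensor product grading.*

*Proof.* The space $S=N^{\mathfrak u_+}=(\mathfrak u_-N)^\perp$ lies in the components with $\phi=0$. By Lemma 2.1.1 it equals $H_0$ there. So $S$ is graded and $N=S\oplus\mathfrak u_-N$.

Thus $S$ generates $N$. Each irreducible $\mathfrak l$-submodule of $S$ generates an irreducible $\mathfrak g$-module, since otherwise $S\cap\mathfrak u_-N\ne0$. This gives the decomposition.

The tensor product grading is a Hodge grading which agrees with the given one on $S$. The two coincide by the uniqueness in Proposition 2.2, applied depth by depth with $C_0$ replaced by $\partial C_1$. ∎

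## 3. Jantzen filtration

In this section we prove Theorem 0.3.1 by comparing the Hodge gradings on the two sides of $\lambda$.

Set $A=\mathbb R[[\varepsilon]]$ and $\mathbb K=\mathbb R((\varepsilon))$. Let $M_A\subset M_{\mathbb K}$ be the generalized Verma modules with highest weight $\lambda+\varepsilon\xi$ over these rings. By definition, $M^j$ is the image of $\{v\in M_A\mid (v,M_A)\subset\varepsilon^jA\}$ in $M_A/\varepsilon M_A$.

We label isotypic components by $\mu$ instead of $\mu+\varepsilon\xi$. For $\mu\ne\lambda$ the Laplacian is $\phi(\mu)+c\varepsilon$, where $c=(\xi|\lambda-\mu)>0$. In particular, $M_{\mathbb K}$ is irreducible.

The field $\mathbb K$ has two orderings, with $\varepsilon>0$ and $\varepsilon<0$. Theorem 0.2.1 gives two Hodge gradings of $M_{\mathbb K}$, whose degrees we denote by $p^+$ and $p^-$.

### 3.1. Lattices

Fix one ordering, and set
$$\Lambda^j=\{v\in M_{\mathbb K}\mid \langle v,v\rangle\in\varepsilon^jA\}.$$
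These are Hodge-graded $A$-lattices with $\varepsilon\Lambda^j=\Lambda^{j+2}$. By the Cauchy–Schwarz inequality, the elements of $(\Lambda^j,\Lambda^{j'})$ have order at least $(j+j')/2$.

**3.1.1. Lemma.** *Each $\Lambda^j$ is stable under $\mathfrak g$.*

*Proof.* An operator $T$ and its adjoint preserve all $\Lambda^j$ if the eigenvalues of $T^\dagger T$ are finite, that is, bounded by a real number. This holds for $T=x\in\mathfrak l$, because $x^\dagger x=\sigma(x)x$ preserves $M_A$.

For $\mathfrak u_\pm$ we use induction on depth. In $C(M_{\mathbb K})_{(\mu)}$, the eigenvalues of $\Delta_0,\Delta_1$ on $C_2$ are finite by induction. Let $v\in C_0$ be a common eigenvector, with eigenvalues $s_0,s_1$. Their difference is finite.

If $s_0s_1\neq0$, then $\partial_0^\dagger\partial_1^\dagger v\in C_2$ is an eigenvector with the same eigenvalues. It is non-zero, since by (2) its squared length is $s_0s_1\langle v,v\rangle$. So $s_0,s_1$ are finite in all cases. Hence $\partial_0,\partial_1:C_1\to C_0$ and their adjoints preserve the lattices. ∎

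**3.1.2.** Put $N_j=\Lambda^j/\Lambda^{j+1}$, identify $N_j$ with $N_{j+2}$ by means of $\varepsilon$, and set $N=N_0\oplus N_1$. Let $B^+$ be the form on $N$ which equals $\varepsilon^{-j}(\,,)\bmod\varepsilon$ on $N_j$. Let $B^-$ equal $B^+$ on $N_0$ and $-B^+$ on $N_1$.

For the ordering $\pm$, the degree $p^\pm$ is a Hodge grading of the $\mathfrak g$-module $(N,B^\pm)$. By Lemma 2.4, $N=\bigoplus L(\nu)\otimes S_\nu$, and the form is non-degenerate on $\mathfrak u_-N$.

### 3.2. The connecting map

Let $\mu\ne\lambda$ and $\phi(\mu)=0$, and put $C=C(M_{\mathbb K})_{(\mu)}$. By Hensel's lemma, $C=C'\oplus C''$, where the eigenvalues of $\Delta_0$ are infinitesimal on $C'$ and are units on $C''$. This decomposition is compatible with the lattices, the grading, $\partial$ and $\partial^*$.

The reduction of $C'$ is the space $H=H_*(\mathfrak u_-,N)_{(\mu)}$ of Lemma 2.1.1. On $C'$, therefore, $\partial$ and $\partial^*$ map $\Lambda^j$ into $\Lambda^{j+1}$.

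So $\partial$ induces an operator $D:H_i\to H_{i-1}$ which interchanges the two parities. It is the connecting map of the sequence
$$0\to N_{j+1}\to\Lambda^j/\Lambda^{j+2}\to N_j\to0 .$$
Its adjoint for $B^\pm$ is induced by $\pm\varepsilon^{-1}\partial^*$. Since $\square=c\varepsilon$ on $C$, we conclude:
$$(H,D,B^\pm,p^\pm)\ \text{ is a Hodge complex with Laplacian }\pm c.\tag{4}$$

**3.2.1. Lemma.** *The lattices $\Lambda^j$ are the same for the two orderings.*

*Proof.* This is clear in depth $0$. For $\mu\ne\lambda$ we claim that
$$\Lambda^jC_0=\partial\{u\in\Lambda^{j-1}C_1\mid(\partial u,\partial\Lambda^{j-1}C_1)\subset\varepsilon^jA\}.$$
The lemma then follows by induction on depth.

If $u$ lies in the set on the right, the class of $\partial u$ in $N_{j-1}$ lies in $\mathfrak u_-N$ and is orthogonal to it. So this class is zero.

Conversely, it suffices to write $m\in\Lambda^jC_0$ as $\partial u$ with $u\in\Lambda^{j-1}C_1$. If $\phi(\mu)\ne0$, take $u=\square^{-1}\partial^*m$. If $\phi(\mu)=0$, use the same formula on $C'$, and take $u=\partial_0^\dagger\Delta_0^{-1}m$ on $C''$. ∎

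Thus $N$ is a single module with two Hodge gradings.

**3.2.2. Lemma.** *The degrees $p^+,p^-$ define a bigrading of each $S_\nu$, and $p^--p^+$ is even on $N_0$ and odd on $N_1$.*

*Proof.* This is clear for $\nu=\lambda$. Assume it in depths smaller than that of $\mu$. Then $H_i=\bigoplus_\nu H_i(\mathfrak u_-,L(\nu))_{(\mu)}\otimes S_\nu$ is bigraded for $i\ge1$.

By (4), the map $D:H_{i+1}\to H_i$ has degrees $0,1$ for each of $p^+,p^-$. It also changes the parity of $p^--p^+$. So it has only components of bidegrees $(0,1)$ and $(1,0)$, and it preserves $e=p^++p^-+i$.

The operator $D^*D=c-DD^*$ on $H_1$ also preserves $e$. Hence $H_0=DH_1$ splits orthogonally according to $e$, and the whole complex is the orthogonal sum of its $e$-components. By the uniqueness in Proposition 2.2, the grading $p^+$ of $H_0$ respects this splitting.

The $e$-component of $H_i$ has parity $e-i$. So $e-i-p^+$ is a polarization of $(H,B^-)$ for which $D$ has degrees $0,1$. It equals $p^-$ for $i\ge1$, and hence, by uniqueness, for $i=0$. Since $H_0=E(\mu)\otimes S_\mu$, the induction is complete. ∎

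**3.2.3.** Let $N[j]$ be the part of $N$ on which $p^--p^+=j$. It is a submodule. Set
$$W_jN=N[j]\oplus N[j-2]\oplus\cdots\subset N_j,$$
and define $W_jH$ in the same way.

We have $D=D'+D''$, where $D'$ raises $j$ by one and $D''$ lowers it by one. Here $D'$ is the component of degree $0$ for $p^+$. Since $c>0$, it is exact by Lemma 2.1.1. Consequently
$$W_jH_i\cap\operatorname{Ker}D=D(W_{j-1}H_{i+1})\qquad(i\ge0).\tag{5}$$

### 3.3. The Verma lattice

By Lemma 3.1.1, $M_A\subset\Lambda^0$. Put $G^j=M_A\cap\Lambda^j$, and let $\bar G^j$ be its image in $N_j$.

**3.3.1. Lemma.** $\bar G^j=W_jN$.

*Proof.* Both sides are submodules of the completely reducible module $N$, and they agree in depth $0$. Assume that they agree in depths smaller than that of $\mu$, where $\phi(\mu)=0$. We have to compare their projections to $H_0$ along $\mathfrak u_-N$.

By (5), $W_jH_0=D(W_{j-1}H_1)$. A class in $W_{j-1}H_1$ lifts to some $u\in C_1(G^{j-1})$ with $\partial u\in G^j$. So $W_jH_0$ lies in the projection of $\bar G^j$.

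Conversely, let $v\in G^j$ be a non-zero vector of type $\mu$. Write $v=\partial u$ with $u\in C_1(G^r)$ and $r$ maximal. If $r\ge j$, the projection of $v$ is zero. Otherwise the reduction $\bar u$ is a cycle. If $r=j-1$, the projection of $v$ is $D[\bar u]\in W_jH_0$.

If $r<j-1$, then $D[\bar u]=0$. By (5), $[\bar u]=D[\bar w]$ for some $w\in C_2(G^{r-1})$ whose reduction is a cycle. The reduction of $u-\partial w$ is then a boundary in the complex of $\bar G^r$, since $\bar G^r$ is a direct summand of $N$. Subtracting a lift of this boundary increases $r$, a contradiction. ∎

### 3.4. Proof of Theorem 0.3.1

By Lemma 3.3.1, $\bigoplus_jG^j/G^{j+1}$ is a free $\mathbb R[\varepsilon]$-module on $\bigoplus_j N[j]$. So lifts to $G^j$ of weight bases of the $N[j]$ form an $A$-basis of $M_A$.

In this basis, the $j$-th diagonal block of the Shapovalov form is $\varepsilon^j$ times an invertible matrix. The block $(j,j')$ with $j\ne j'$ has order greater than $(j+j')/2$. Hence the off-diagonal blocks can be removed by a change of basis which is the identity modulo $\varepsilon$.

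It follows that $M^j$ is the image of $G^j$, and
$$M^j/M^{j+1}\cong\bar G^j/\bar G^{j-2}\cong N[j].$$
This module is completely reducible.

Finally, $D'$ is exact and preserves $i+j$. Its Euler characteristic gives the formula of the theorem when $\mu\ne\lambda$ and $\phi(\mu)=0$. If $\phi(\mu)\neq0$, all the homology vanishes. The case $\mu=\lambda$ is clear. ∎

## 4. Vacuum modules

Let $\mathfrak g$ be the affinization of $\dot{\mathfrak g}$, with modes $x_m$, and let $I$ consist of the simple roots of $\dot{\mathfrak g}$. Depth is now the energy $d$. Set $\kappa=k+h^\vee$. On the component of $V_k$ with energy $d$ and $\dot{\mathfrak g}$-type $\mu$ one has
$$\phi=\kappa d-C(\mu),\qquad C(\mu)=\tfrac12(\mu+2\dot\rho|\mu)\ge0 .$$

### 4.1. Proof of Corollary 0.4.1

An $R$-filtration is preserved by $x_m$ for $m\ge0$, and is raised by at most one by $x_{-m}$. By adjointness, $x_0$ preserves the orthogonal grading $F_p\cap F_{p-1}^\perp$, and $x_{-m}$ has degrees $0,1$ for $m>0$. So this is a Hodge grading, and Theorem 0.2.1 applies. ∎

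### 4.2. Sugawara operators

**Lemma.** *If $\kappa>0$, the Sugawara operators $L_{-n}$, $n\ge2$, raise the Hodge filtration of $V_k$ by at most one.*

*Proof.* They raise it by at most two. Let $T$ be the component of $L_{-n}$ of degree $2$. The relation $[L_{-n},x_m]=-mx_{m-n}$ shows that $T$ commutes with $\dot{\mathfrak g}$. For $m>0$ it also shows that $T$ commutes with the degree $1$ part of $x_{-m}$ and with the degree $0$ part of $x_m$.

Suppose that $T\ne0$, and take a component $(\mu,d)$ with minimal $d$ on which $T$ is non-zero. Since $T$ kills $\partial_1C_1$, Lemma 2.1.1 gives $\phi\ge0$ on this component.

The image of this component under $T$ is killed by $\partial_0^\dagger$. But it lies in the component $(\mu,d+n)$, where $\phi>0$ and $\partial_0^\dagger$ is injective. This is a contradiction. ∎

### 4.3. Cosets

**Proposition.** *Let $N=\bigoplus_{d\ge0}N_d$ be a $\mathfrak g$-module of real level with $\kappa>0$, equipped with a Hodge grading. Let $S$ be the space of vectors killed by all $x_m$, $m\ge0$. Then the induced filtration polarizes the form on each $S_d$. Moreover, the graded character of $\operatorname{gr}S$ is the coefficient of the trivial $\dot{\mathfrak g}$-character in $R(1)\operatorname{ch}_tN$.*

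*Proof.* Here $\Omega$ need not be a scalar. Consider the symmetric forms
$$Q_s(u,v)=((s+\Omega/2)u,v).$$
We first show, by induction on $d$, that $F$ polarizes $Q_s$ on $N_d$ for all $s>\kappa d$.

Fix $\mu$ and $s\ge\kappa d$, and let $C$ be the component $(\mu,d)$ of $C(N)$. By (1), $Q_s=((c+\square)\,\cdot,\cdot)$ on $C$, where $c=s-\kappa d+C(\mu)\ge0$. By induction, $F$ polarizes $Q_s$ on $C_i$ for $i\ge1$.

The space $F_pC$ is stable under $\partial^*$. Let $\pi_p$ be the orthogonal projection onto it, and set
$$\square_p=\partial^*\pi_p\partial+\pi_p\partial\partial^* .$$
This operator on $F_pC$ commutes with $\partial^*$. For $y,y'\in F_pC$ one has
$$((c+\square_p)y,y')=Q_s(y,y')-((1-\pi_p)\partial y,(1-\pi_p)\partial y').$$
The vector $(1-\pi_p)\partial y'$ has degree $p+1$, and it vanishes for $y'\in F_{p-1}$. So a vector $y$ in the kernel of $c+\square_p$ is $Q_s$-orthogonal to $F_{p-1}$ and satisfies $(-1)^pQ_s(y,y)\le0$. Therefore
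$$c+\square_p\ \text{ is invertible on }F_pC_i\ \text{ for }i\ge1.\tag{6}$$

If $u\in F_pC_0$ is killed by $c+\square_p$, then $\partial^*u=0$ by (6), and so $cu=0$. Thus $Q_s$ is non-degenerate on every $F_pC_0$ for all $s>\kappa d$. Letting $s\to\infty$, we see that it has the same signature on each $F_pC_0$ as $(\,,)$. Hence $F$ polarizes $Q_s$, and the induction is complete.

Now take $\mu=0$. By (6) with $c=0$, the complex $(F_pC,\partial^*)$ is exact in positive degrees. This gives the character of $\operatorname{gr}S$.

Also by (6), the generalized kernel of the self-adjoint operator $\square_p$ on $F_pC_0$ is $F_pS_d$. So $F_pS_d$ is non-degenerate, and $\square_p$ is invertible on its orthogonal complement.

Let $u\in F_pS_d$ be orthogonal to $F_{p-1}S_d$. For $c=s-\kappa d>0$, the vector
$$u_c=u-c\,(c+\square_{p-1})^{-1}\pi_{p-1}u=u+O(c)$$
is $Q_s$-orthogonal to $F_{p-1}C_0$. Hence
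$$0\le(-1)^pQ_s(u_c,u_c)=(-1)^pc\,(u_c,u).$$
Dividing by $c$ and letting $c\to0$ gives $(-1)^p(u,u)\ge0$. By non-degeneracy, the inequality is strict for $u\ne0$. ∎

## 5. Virasoro algebra

In this section we prove Theorem 0.4.2. Let $\dot{\mathfrak g}=\mathfrak{sl}_2$ and $\kappa=2/(2n+1)$.

We write $q$ for the energy variable and $\chi_j=z^j+\cdots+z^{-j}$ for the character of spin $j$. We use the notation $(a)_r=\prod_{i=0}^{r-1}(1-aq^i)$ and $(a,b,\dots)_r=(a)_r(b)_r\cdots$.

On the component of spin $j$ and energy $d$ one has $\phi=\kappa(d-d_j)$, where
$$d_j=(2n+1)j(j+1)/2.$$

### 5.1. The Hodge character of $V_k$

Define $a_j,b_j$ by
$$(tq,tqz,tq/z)_\infty\operatorname{ch}_tV_k=\sum_ja_j\chi_j,\qquad (q,qz,q/z)_\infty\operatorname{ch}_tV_k=\sum_jb_j\chi_j .$$

The weight $k\Lambda_0$ is admissible, with simple integral roots $\alpha$ and $(2n+1)\delta-\alpha$. Its BGG resolution (see [Ar]) shows that $H_j(\mathfrak u_-,V_k)$ is the irreducible module of spin $j$, placed in energy $d_j$. So Theorem 0.2.2 gives
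$$a_j=O(q^{d_j}),\qquad b_j\text{ is a polynomial in }q\text{ of degree}\le d_j,\qquad [q^{d_j}]a_j=t^j\,[q^{d_j}]b_j.\tag{7}$$

These conditions determine $\operatorname{ch}_tV_k$ among series with constant term $1$. Indeed, a lowest term $\chi_jq^d$ in the difference of two solutions contributes equally to $a_j$ and $b_j$. This forces $d=d_j$ and $t^j=1$, so $j=d=0$.

**5.1.1.** We solve (7) by an expansion in Macdonald polynomials. Expansions of this shape were proposed for Macdonald indices in [BN].

Let $P_r=z^r+\cdots$ be the monic Rogers polynomial of degree $2r$ in $z^{1/2}$, with parameter $tq$. These polynomials are orthogonal for the pairing
$$\{f,g\}=[\chi_0]\Bigl(fg\,\frac{(q,qz,q/z)_\infty}{(tq,tqz,tq/z)_\infty}\Bigr).$$
Rogers' connection formula reads
$$\chi_j=\sum_{r\le j}U_{jr}P_r,\qquad U_{r+i,r}=(tq)^i\frac{(1/t)_i\,(q^{2r+1})_i}{(q)_i\,(tq^{2r+2})_i};$$
see [GR], Sections 7.4 and 7.6. Set
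$$A_r=(-1)^rt^{(n+1)r}q^{d_r}\frac{(q^{r+1})_r}{(tq^{r+1})_r}.$$

**5.1.2. Proposition.** *One has*
$$\operatorname{ch}_tV_k=\frac1{(tq,tqz,tq/z)_\infty}\sum_{r\ge0}\frac{A_rP_r}{\{P_r,P_r\}},\qquad b_j=\sum_{r\le j}U_{jr}A_r .$$

*Proof.* Define a series by the first formula. Its coefficients $b_j$ are given by the second formula, by orthogonality. We check (7).

We have $P_r=\chi_r+O(q)$ and $\{P_r,P_r\}=1+O(q)$. Hence $a_j=(-1)^jt^{(n+1)j}q^{d_j}+\cdots$.

By Lemma 6.1, $b_j$ is a polynomial. At $q=\infty$ the function $U_{jr}$ has degree $r-j$, and $A_r\sim(-1)^rt^{nr}q^{d_r}$. So the highest term of $b_j$ is $(-1)^jt^{nj}q^{d_j}$, and (7) holds. ∎

### 5.2. The coset

The level one module $V_1$ is unitary, and
$$\operatorname{ch}V_1=(q)_\infty^{-1}\sum_{j\ge0} q^{j^2}(1-q^{2j+1})\chi_j .$$
Give it degree $0$. Then $N=V_k\otimes V_1$ has a Hodge grading, and Proposition 4.3 applies to it. Let $S\subset N$ be the corresponding subspace. We obtain
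$$\operatorname{ch}_t\operatorname{gr}S=\frac1{(q)_\infty}\sum_{r\ge0}A_r\sum_{j\ge r}U_{jr}\,q^{j^2}(1-q^{2j+1}).$$

A limiting case of Rogers' ${}_6\phi_5$ summation ([GR], (2.7.1)) is
$$\sum_{i\ge0}(1-aq^{2i})\frac{(a,b)_i}{(q,aq/b)_i}\,q^{i(i-1)}(aq/b)^i=\frac{(a)_\infty}{(aq/b)_\infty}.$$
With $a=q^{2r+1}$ and $b=1/t$, it evaluates the inner sum as $q^{r^2}(q^{2r+1})_\infty/(tq^{2r+2})_\infty$. Therefore
$$\operatorname{ch}_t\operatorname{gr}S=\sum_{r\ge0}(-1)^rt^{(n+1)r}q^{(2n+3)r(r+1)/2-r}\frac{1-tq^{2r+1}}{(q)_r\,(tq^{r+1})_\infty}.$$

This is the Rogers–Selberg series. By [A], Section 7.3, its coefficient of $t^pq^d$ is the number of partitions of $d$ of the form
$$m_1\ge\dots\ge m_p\ge2,\qquad m_i-m_{i+n}\ge2.\tag{8}$$

### 5.3. Proof of Theorem 0.4.2

The coset Virasoro operators $L_m$ of [GKO] preserve $S$, and $L_m$ is adjoint to $L_{-m}$. Their central charge is
$$1-\frac{6}{\kappa(\kappa+1)}=c_{2n+3,2}.$$

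Each $L_{-m}$, $m\geq 2$, is a linear combination of the Sugawara operators of the two factors and of products of one current from each factor. By Lemma 4.2, it raises the Hodge filtration by at most one.

Let $S'\subset S$ be the Virasoro submodule generated by the vacuum vector. It maps onto $V_c$. Denoting PBW filtrations by $F'$, we get
$$\dim F'_p(V_c)_d\le\dim F'_pS'_d\le\dim F_pS_d .$$

By a theorem of Feigin and Frenkel [FF], the vectors $L_{-m_1}\cdots L_{-m_p}|0\rangle$ satisfying (8) form a basis of $V_c$. So the left-hand side is at least the number of partitions (8) of $d$ with at most $p$ parts. By 5.2, this number equals the right-hand side.

Hence $S=S'\cong V_c$ and $F=F'$. The form on $S$ is the Shapovalov form, and by Proposition 4.3 this filtration polarizes it. ∎

## 6. Appendix

Here we prove the lemma used in 5.1.2.

**6.1. Lemma.** *The rational function $\sum_{r=0}^jU_{jr}A_r$ is a polynomial in $q$ and $t$.*

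*Proof.* One has
$$U_{jr}A_r=(-1)^rt^{(n+1)r}q^{d_r}\,(tq)^{j-r}(1/t)_{j-r}\;\frac{(q)_{j+r}}{(q)_{j-r}(q)_r}\;\frac{1-tq^{2r+1}}{(tq^{r+1})_{j+1}} .$$
All factors except the last fraction combine to a polynomial. So the only possible poles are simple poles along the curves $tq^m=1$.

Put $r'=m-1-r$. The factor $1-tq^m$ occurs in the denominator of the $r$-th term exactly when $0\le r'\le j$. Multiplying that term by $1-tq^m$ and setting $t=q^{-m}$ gives
$$\frac{(-1)^{m-1}q^{(1-m)j}}{(q)_{m-1}}\cdot\frac{(q)_{j+r}(q)_{j+r'}\;q^{r(r+1)/2+r'(r'+1)/2-nrr'}}{(q)_{j-r}(q)_{j-r'}(q)_r(q)_{r'}}\,\bigl(q^{-r}-q^{-r'}\bigr).$$
This expression is antisymmetric in $r$ and $r'$, so the residues cancel. ∎
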